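\documentclass{amsart}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{\sc{Theorem:}}[section]
\newtheorem{lemma}[theorem]{\sc{Lemma:}}
\newtheorem{proposition}[theorem]{\sc{Proposition:}}
\newtheorem{corollary}[theorem]{\sc{Corollary:}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc{Remark:}}
\numberwithin{equation}{section}

\begin{document}

\title[ENTROPY PRODUCTION AND METRIZABILITY]{ENTROPY PRODUCTION AND METRIZABILITY OF ANOSOV THERMOSTATS ON SURFACES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Let \(M\) be a closed, oriented surface. We find all Anosov thermostats on \(M\) whose force is quadratic in the velocity and whose entropy production is zero. We also prove that an affine connection with Anosov geodesic flow has zero entropy production iff it is projectively equivalent to a Levi-Civita connection, and that it is geodesically complete iff its geodesics are those of a metric connection. The proofs rest on the holomorphic convexity of the twistor space of the flow. For Riemannian geodesic flows this convexity answers a question of Bohr, Lefeuvre and Paternain.
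\end{abstract}
\maketitle

\section{Introduction}

Fix a closed, connected, oriented surface \(M\) with a Riemannian metric \(g\), and let \(v^{\perp}\) denote the rotation of a tangent vector \(v\) by \(\pi/2\). All data are smooth. A real function \(\lambda\) on the unit tangent bundle \(SM\) prescribes the geodesic curvature of unit speed curves through
\[\nabla^{g}_{\dot\gamma}\dot\gamma=\lambda(\gamma,\dot\gamma)\,\dot\gamma^{\perp}.\]
The resulting flow \(\varphi_{t}\) on \(SM\) is called a \emph{thermostat}. Its generator is
\[F:=X+\lambda V,\]
where \(X\) generates the geodesic flow and \(V\) the rotation of the fibres. With \(X_{\bot}:=[X,V]\) and \(K\) the Gaussian curvature, one has \([V,X_{\bot}]=X\) and \([X,X_{\bot}]=-KV\). These three vector fields preserve the Liouville volume \(d\Sigma^{3}\), so the divergence of \(F\) is \(V(\lambda)\).

Let \(\Omega_{k}\) be the space of \(u\in C^{\infty}(SM,\mathbb{C})\) with \(Vu=iku\). Every smooth function has a Fourier expansion \(u=\sum u_{k}\) with \(u_{k}\in\Omega_{k}\), and we say that \(u\) has \emph{degree} \(d\) if \(u_{k}=0\) for \(|k|>d\). The operators \(\eta_{\pm}:=\frac12(X\pm iX_{\bot})\) of \cite{GK} map \(\Omega_{k}\) to \(\Omega_{k\pm1}\). The words \emph{even} and \emph{odd} refer to the flip \((x,v)\mapsto(x,-v)\). We study two classes of thermostats.
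\begin{itemize}
\item We call \(\lambda\) \emph{quadratic} if it has degree \(2\). This class contains the magnetic flows (\(\lambda\in C^{\infty}(M)\)), the Gaussian thermostats (\(\lambda=\langle E,v^{\perp}\rangle\) for a vector field \(E\)), and their perturbations by symmetric \(2\)-tensors.
\item We call \(\lambda\) \emph{projective} if it is odd and has degree \(3\). The geodesics of any affine connection on \(M\), reparametrized by \(g\)-arc length, are the trajectories of such a thermostat. Changing \(g\) only changes the time parameter, so we may call the connection \emph{Anosov} when this flow is Anosov.
\end{itemize}
Besides perturbations of negatively curved metrics, the Anosov connections include the negatively curved Weyl connections \cite{Woj} and those defining convex projective structures in genus \(\geq2\) \cite{Ben,MP}.

Suppose that \(\varphi_{t}\) is Anosov, with splitting \(T(SM)=\mathbb{R}F\oplus E^{s}\oplus E^{u}\). By a theorem of Ghys \cite{Ghys} the flow is transitive and the Euler characteristic \(\chi\) of \(M\) is negative. The flow has a unique SRB measure \(\nu\), and its \emph{entropy production} is
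\[e:=-\int_{SM}V(\lambda)\,d\nu .\]
Ruelle \cite{Rue} showed that \(e\geq0\). Equality holds precisely when the flow preserves a smooth volume \(\rho\,d\Sigma^{3}\) (see Lemma~\ref{lem:zero}), that is, when the cohomological equation
\begin{equation}\label{eq:coh}
F(\log\rho)=-V(\lambda)
\end{equation}
has a smooth solution. The problem is to recognize from \(\lambda\) whether this happens.

For \(\lambda=\lambda_{0}+\langle E,v^{\perp}\rangle\) the answer was found by Dairbekov and Paternain \cite{DP}: \(e=0\) iff \(E\) is a gradient. Their proof shows, by a Pestov identity, that the ray transform is injective on functions and \(1\)-forms modulo exact forms. In higher degree the results known to us are of two kinds. The first kind concerns special families. Benoist \cite{Ben} proved that the Hilbert geodesic flow of a strictly convex projective manifold preserves a volume only in the hyperbolic case, and positivity of \(e\) was obtained in \cite{Pat,MP} for thermostats built from a holomorphic differential and the metric which solves an associated vortex equation. The second kind is infinitesimal. Ainsworth \cite{Ain}, extending the work of Paternain, Salo and Uhlmann \cite{PSU}, solved the tensor tomography problem in degree \(2\) for Anosov magnetic flows. He then considered the entropy production \(e(s)\) of \(X+(\lambda_{0}+sq)V\), for \(q\) a symmetric \(2\)-tensor, and showed that \(e''(0)=0\) iff \(V(q)=(X+\lambda_{0}V)u\) with \(u\) of degree \(1\).

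Tensor tomography does not settle the non-perturbative problem. Once \(\lambda\) has degree \(2\) or more, the term \(\lambda V\) shifts Fourier modes further than \(X\) does, and \(\log\rho\) need not have finite degree. We show that a specific negative power of \(\rho\) does, and obtain a complete answer for both classes. In the first statement \(V^{-1}\) denotes the fibrewise primitive of mean zero.

\begin{theorem}\label{thm:quad} Let \(\lambda\) be quadratic and suppose that its flow is Anosov. The following are equivalent:
\begin{enumerate}
\item the entropy production is zero;
\item the flow preserves \(P^{-2}d\Sigma^{3}\) for some positive function \(P\) of degree \(1\);
\item there are \(f,B\in C^{\infty}(M,\mathbb{R})\) and a divergence free vector field \(J\) on \(M\) such that
\begin{equation}\label{eq:class}
\lambda=P^{2}\left(B-V^{-1}X(P^{-2})\right),\qquad P=e^{f}\left(\sqrt{1+e^{4f}|J|^{2}}-e^{2f}\langle J,v\rangle\right).
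\end{equation}
\end{enumerate}
Conversely, for every such triple \((f,B,J)\), formula \eqref{eq:class} defines a quadratic \(\lambda\) whose flow preserves \(P^{-2}d\Sigma^{3}\).
\end{theorem}

The vector field \(J\) is the fibre average of \(P^{-2}v\), that is, the current carried by the invariant volume. The case \(J=0\) gives the flows found in \cite{DP}. Small triples on a negatively curved surface give Anosov examples with non-zero current. In the reversible setting of affine connections only the Riemannian examples survive.

\begin{theorem}\label{thm:aff} Let \(\nabla\) be an Anosov affine connection on a closed, oriented surface.
\begin{enumerate}
\item The entropy production is zero iff \(\nabla\) has the same unparametrized geodesics as a Riemannian metric.
\item \(\nabla\) is geodesically complete iff it has the same parametrized geodesics as a connection, possibly with torsion, which preserves a Riemannian metric. Equivalently, its geodesics are the trajectories of a Gaussian thermostat, run at constant speed.
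\end{enumerate}
\end{theorem}

Thus, for Anosov connections, metrizability, which is governed by an overdetermined system of partial differential equations \cite{BDE}, is equivalent to the Poincar\'e map of every closed geodesic having determinant one. Combined with Beltrami's theorem, part (1) recovers Benoist's result for surfaces. Part (2) is a converse to the completeness of metric connections on closed manifolds.

We record two applications. The first returns to the family of \cite{Ain}.

\begin{corollary}\label{cor:pencil} Let \(\lambda_{0}\in C^{\infty}(M,\mathbb{R})\), let \(q\) be a trace free symmetric \(2\)-tensor, and let \(e(s)\) be the entropy production of \(X+(\lambda_{0}+sq)V\).
\begin{enumerate}
\item If \(q\neq0\) is divergence free, then \(e(s)>0\) for every \(s\neq0\) at which the flow is Anosov.
\item Let \(\lambda_{0}=0\) and let the geodesic flow be Anosov. If \(e(s)=0\) along a sequence of non-zero \(s\to0\), then \(V(q)=X\langle b,v\rangle\) for a steady solution \(b\) of the Euler equations: \(\operatorname{div}b=0\) and \(\nabla^{g}_{b}b\) is a gradient.
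\end{enumerate}
\end{corollary}

\begin{remark} Every divergence free field \(b\) gives a trace free \(q\) with \(V(q)=X\langle b,v\rangle\), and then \(e''(0)=0\) by \cite{Ain}. The field \(b=(\operatorname{grad}\phi)^{\perp}\) is not steady if \(d\phi\wedge d\Delta\phi\not\equiv0\). In that case \(e(s)>0\) for all small \(s\neq0\). So the criterion of \cite{Ain} must be read as a statement about \(e''(0)\); it does not imply that the perturbed flows have zero entropy production.
\end{remark}

A Finsler metric is \emph{Douglas} if its geodesics are, up to reparametrization, those of an affine connection.

\begin{corollary}\label{cor:douglas} A Douglas metric with Anosov geodesic flow on a closed, oriented surface is the sum of a Riemannian norm and a closed \(1\)-form.
\end{corollary}

We now describe the proofs. To treat the two classes together we put
\[n=1\ \mbox{ in the quadratic case},\qquad n=2\ \mbox{ in the projective case},\qquad m:=n+1.\]
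Then \(\lambda_{j}=0\) unless \(|j|\leq m\) and \(j\equiv1\pmod n\). If \(\rho\) solves \eqref{eq:coh}, the function \(P=\rho^{-n/m}\) solves the linear equation \(FP=\frac{n}{m}V(\lambda)P\), to which the next theorem applies.

\begin{theorem}\label{thm:degree} Let \(\lambda\) be quadratic or projective, with Anosov flow. Let \(d\geq1\) be an integer and let \(a,u\in C^{\infty}(SM,\mathbb{C})\), with \(a\) of degree \(1\). If \(n=2\), assume that \(a\) is odd and \(u(x,-v)=(-1)^{d}u(x,v)\). If
\[Fu-\tfrac{d}{m}V(\lambda)u+au\]
has degree \(d+1\), then \(u\) has degree \(d\).
\end{theorem}

For \(\lambda\in C^{\infty}(M)\) and \(a=0\) this is a tensor tomography statement. It is the main theorem of \cite{Ain} when \(d=1\), and is due to \cite{PSU,Gui} when \(\lambda=0\). We claim no priority for such special cases. What matters here is that \(\lambda_{\pm m}\) may be non-zero. Following \cite{PSU,Ain}, we argue by duality from a surjectivity theorem for the adjoint operator.

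\begin{theorem}\label{thm:surj} Let \(\lambda\) and \(a\) be as in Theorem~\ref{thm:degree} and let \(N>m\) be an integer. Let \(h\in\Omega_{k}\), where \(k\geq N-1\) and \(k\equiv N-1\pmod n\). Then there is a distribution \(w=\sum_{j\geq N}w_{j}\) on \(SM\) such that
\[Fw+\tfrac{N}{m}V(\lambda)w+aw=h.\]
\end{theorem}

In \cite{PSU,Ain} distributions of this kind are built from the Pestov identity and from products of solutions whose lowest mode is a holomorphic \(1\)-form. Here the zero section of the relevant disc bundle need not be holomorphic, and that starting point is lost. We use H\"ormander's \(L^{2}\) method instead, on the \emph{twistor space} \(Z\). This is the open unit disc bundle of \(TM^{\otimes n}\), with a complex structure determined by \(F\) which is recalled in Section~\ref{sec:twistor}. For affine connections it goes back to \cite{OR} and was exploited in \cite{LM,Met1}. For \(n=1\) it is the interior of the transport twistor space of Bohr and Paternain, defined in \cite{BP1} for geodesic flows and in \cite{BP2} for quadratic \(\lambda\). Bohr, Lefeuvre and Paternain \cite{BLP} asked whether the twistor space of an Anosov surface has holomorphically convex interior. It does.

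\begin{theorem}\label{thm:convex} Let \(\lambda\) be quadratic or projective, with Anosov flow. Then \(Z\) has a smooth exhaustion function which is strictly plurisubharmonic outside a compact set, and so \(Z\) is holomorphically convex. Either \(Z\) is Stein, or it contains exactly one irreducible compact complex curve, and this curve is a smooth section of \(Z\to M\).
\end{theorem}

For other polynomial \(\lambda\) the complex structure is singular along the zero section. We prove nothing about those thermostats, nor about manifolds of higher dimension.

\section{Riccati Estimates and Pseudoconvexity of Twistor Space}
\label{sec:twistor}

In this section and the next, \(\lambda\) is quadratic or projective and \(\varphi_{t}\) is Anosov. Put \(Y:=[V,F]=-X_{\bot}+V(\lambda)V\). Then \(F,Y,V\) is a frame of \(T(SM)\), and the commutation relations give
\begin{equation}\label{eq:FY}
[F,Y]=-\lambda F-V(\lambda)Y+\mathbb{K}V,\qquad \mathbb{K}:=K+X_{\bot}(\lambda)+\lambda^{2}+F(V(\lambda)).
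\end{equation}
We use the following result of \cite{DP}, valid for every Anosov thermostat (see also \cite[\S2.2]{Pat}): \(V\) is nowhere contained in \(\mathbb{R}F\oplus E^{u}\) or in \(\mathbb{R}F\oplus E^{s}\).

\begin{lemma}\label{lem:super} There is a smooth function \(y>0\) on \(SM\), even if \(n=2\), such that
\[\mathcal{J}y:=F^{2}y+V(\lambda)Fy+\mathbb{K}y<0.\]
\end{lemma}
\begin{proof} Let \(\xi_{t}\) be a covector transported along an orbit by the flow, with \(\xi_{t}(F)=0\). For any vector field \(A\) we have \(\frac{d}{dt}\xi_{t}(A)=\xi_{t}([F,A])\). Hence \(x(t):=\xi_{t}(V)\) satisfies \(\dot x=-\xi_{t}(Y)\) and, by \eqref{eq:FY},
\[\ddot x+V(\lambda)\dot x+\mathbb{K}x=0.\]
Let \(\xi^{+}\) and \(\xi^{-}\) be non-zero covectors annihilating \(\mathbb{R}F\oplus E^{u}\) and \(\mathbb{R}F\oplus E^{s}\) respectively. By transversality, \(r^{\pm}:=-\xi^{\pm}(Y)/\xi^{\pm}(V)\) are well defined continuous functions on \(SM\), and they differ at every point. Along orbits they have the form \(\dot x/x\), so
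\begin{equation}\label{eq:ric}
Fr^{\pm}+(r^{\pm})^{2}+V(\lambda)r^{\pm}+\mathbb{K}=0.
\end{equation}
The norm of \(\xi^{+}_{t}\) grows exponentially and that of \(\xi^{-}_{t}\) decays exponentially, and these norms are comparable to \(|\xi^{\pm}_{t}(V)|\). So there are \(c,C>0\) with \(\pm\int_{0}^{t}r^{\pm}\circ\varphi_{s}\,ds\geq ct-C\) for \(t\geq0\). Subtracting the two equations \eqref{eq:ric} gives
\[r^{+}+V(\lambda)=-r^{-}-F\log|r^{+}-r^{-}|,\]
so \(r^{+}+V(\lambda)\) obeys the same kind of lower bound as \(r^{+}\). Therefore the integrals
\begin{align*}
y_{1}&:=\int_{0}^{\infty}\exp\left(-\int_{-t}^{0}(r^{+}+V(\lambda))\circ\varphi_{s}\,ds\right)dt,\\
y_{0}&:=\int_{0}^{\infty}\exp\left(-\int_{0}^{t}r^{+}\circ\varphi_{s}\,ds\right)y_{1}\circ\varphi_{t}\,dt
\end{align*}
converge uniformly to positive continuous functions. They satisfy \((F+r^{+}+V(\lambda))y_{1}=1\) and \((F-r^{+})y_{0}=-y_{1}\), so \(Fy_{0}\) and \(F^{2}y_{0}\) are continuous. By \eqref{eq:ric},
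\[\mathcal{J}y_{0}=(F+r^{+}+V(\lambda))(F-r^{+})y_{0}=-1.\]
Using a partition of unity and mollifying in flow boxes, we find a smooth \(y\) such that \(y,Fy,F^{2}y\) are uniformly close to \(y_{0},Fy_{0},F^{2}y_{0}\). Then \(y>0\) and \(\mathcal{J}y<0\). If \(n=2\), the flip changes the signs of \(F\) and \(V(\lambda)\) and preserves \(\mathbb{K}\). It then commutes with \(\mathcal{J}\), and we replace \(y\) by its even part.
\end{proof}

We now recall the complex structure. Let \(\pi:Z\to M\) be the open unit disc bundle of the complex line bundle \(TM^{\otimes n}\), and let \(S\) be its zero section. The map
\[SM\times(0,\infty)\to Z\setminus S,\qquad (x,v,\tau)\mapsto(e^{-\tau}v)^{\otimes n},\]
is an \(n\)-sheeted covering, and we shall compute upstairs. For \(u\) of finite degree put \(u[\tau]:=\sum e^{-k\tau}u_{k}\), and define
\[F[\tau]:=e^{-\tau}\eta_{+}+e^{\tau}\eta_{-}+\lambda[\tau]V=F+i\tau Y+O(\tau^{2}),\]
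\[\overline{U}:=\tau(V+i\partial_{\tau}),\qquad \overline{W}:=F[\tau].\]
We write \(U\) and \(W\) for the complex conjugates of these two vector fields. For \(n=2\) the deck transformation fixes \(U\) and changes the sign of \(W\).

In an isothermal coordinate \(z\), with \(g=e^{2\sigma}|dz|^{2}\) and fibre angle \(\theta\), one has \(V=\partial_{\theta}\) and \(\eta_{+}=e^{-\sigma+i\theta}(\partial_{z}+i\sigma_{z}\partial_{\theta})\), and \(\eta_{-}\) is the conjugate of \(\eta_{+}\). Put \(\mu:=e^{-\tau+i\theta}\) and \(\zeta:=\mu^{n}\), so that \((z,\zeta)\) are smooth coordinates on \(Z\). Then
\[e^{\sigma}\overline{W}=\mu\partial_{z}+\mu^{-1}\partial_{\bar z}+\Lambda V,\qquad \Lambda:=e^{\sigma}\lambda[\tau]+i(\mu\sigma_{z}-\mu^{-1}\sigma_{\bar z}).\]
Here \(\Lambda\) is a Laurent polynomial in \(\mu\) whose exponents are \(\geq-m\) and \(\equiv1\pmod n\). Since \(V=in(\zeta\partial_{\zeta}-\bar\zeta\partial_{\bar\zeta})\), we get
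\begin{equation}\label{eq:local}
\overline{U}=-2in\tau\bar\zeta\partial_{\bar\zeta},\qquad e^{\sigma}\mu\overline{W}=\Xi-in\mu\Lambda\bar\zeta\partial_{\bar\zeta},\qquad \Xi:=\partial_{\bar z}+\mu^{2}\partial_{z}+in\mu^{m}\Lambda\,\partial_{\zeta}.
\end{equation}
The coefficients of \(\Xi\) are polynomials in \(\zeta\). Consequently the bundle spanned by \(\overline{U},\overline{W}\) extends smoothly across \(S\) as the span of \(\partial_{\bar\zeta},\Xi\), and \([\partial_{\bar\zeta},\Xi]=0\). It meets its conjugate trivially, because \(|\mu|<1\). By the Newlander--Nirenberg theorem it is the bundle \(T^{0,1}Z\) of a complex structure. The fibres of \(\pi\) are complex curves, although \(\pi\) is not holomorphic.

To work near the boundary, fix a small \(\tau_{0}>0\), let \(\mathcal{R}:=C^{\infty}(SM\times[0,\tau_{0}],\mathbb{C})\), and let \(\mathcal{V}\) be the \(\mathcal{R}\)-module of vector fields with basis
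\[F,\qquad\tau Y,\qquad\tau V,\qquad\tau\partial_{\tau}.\]
(This is a foliated version of the edge structures of \cite{Maz}.) It contains \(\tau A\) for every smooth vector field \(A\). It is closed under brackets, and \([\mathcal{V},\tau\mathcal{V}]\subset\tau\mathcal{V}\). Writing \(\equiv\) for equality modulo \(\tau\mathcal{V}\), we have
\[F\equiv\tfrac12(W+\overline{W}),\quad \tau Y\equiv\tfrac{1}{2i}(\overline{W}-W),\quad \tau V=\tfrac12(U+\overline{U}),\quad \tau\partial_{\tau}=\tfrac{1}{2i}(\overline{U}-U).\]
So, if \(\tau_{0}\) is small enough, \(U,W,\overline{U},\overline{W}\) is also a basis of \(\mathcal{V}\). We call a differential form \emph{regular} if its coefficients in this basis belong to \(\mathcal{R}\). The exterior derivative of a regular form is regular.

Fix a Hermitian metric \(\omega_{0}\) on \(Z\) for which \(U,W\) are orthonormal when \(\tau\leq\tau_{0}\). Regular forms are bounded for \(\omega_{0}\), and near \(\tau=0\) the volume form of \(\omega_{0}\) is comparable to \(\tau^{-3}d\Sigma^{3}d\tau\).

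\begin{proposition}\label{prop:levi} Let \(y\) be given by Lemma~\ref{lem:super}, and let \(\psi\in C^{\infty}(Z,\mathbb{R})\) equal \(-\log(\tau y)\) for \(\tau\leq\tau_{0}\). Then \(\psi\) is an exhaustion function, \(\omega_{0}\) is complete, and there are \(c,C>0\) such that
\[c\,\omega_{0}\leq i\partial\bar\partial\psi\leq C\omega_{0}\]
outside a compact set.
\end{proposition}
\begin{proof} Clearly \(\psi\) is an exhaustion function. With \(r:=Fy/y\), we have
\[\overline{U}\psi=-i,\qquad \overline{W}\psi=-r\qquad\mbox{modulo }\tau\mathcal{R}.\]
Thus \(d\psi\) is regular, and in particular bounded, so \(\omega_{0}\) is complete. The form \(\partial\bar\partial\psi\) is regular too, and it suffices to show that it is positive definite at \(\tau=0\). Using \(\overline{W}\equiv F+i\tau Y\) and \eqref{eq:FY}, we find
\begin{align*}
[U,\overline{U}]&=-2i\tau V=-i(U+\overline{U}),\\
[U,\overline{W}]&\equiv2\tau Y\equiv-i(\overline{W}-W),\\
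[W,\overline{W}]&\equiv2i\tau[F,Y]\equiv-V(\lambda)(\overline{W}-W)+i\mathbb{K}(U+\overline{U}).
\end{align*}
For vector fields \(A,A'\) of type \((1,0)\),
\[\partial\bar\partial\psi(A,\overline{A'})=A(\overline{A'}\psi)-\bar\partial\psi([A,\overline{A'}]).\]
Since \(U\) maps \(\mathcal{R}\) into \(\tau\mathcal{R}\), the matrix of \(\partial\bar\partial\psi\) in the frame \(U,W\) at \(\tau=0\) is
\[\begin{pmatrix}1&-ir\\ ir&-Fr-V(\lambda)r-\mathbb{K}\end{pmatrix}.\]
Its determinant is \(-(Fr+r^{2}+V(\lambda)r+\mathbb{K})=-\mathcal{J}y/y\), which is positive.
\end{proof}

Next we determine the compact curves. For \(n=2\), holomorphic sections of \(\pi\) correspond to Weyl connections in the projective class \cite{Met1}, and their uniqueness is a theorem of Mettler \cite{Met2}. We write \(K_{Z}\) for the canonical bundle of \(Z\).

\begin{lemma}\label{lem:curve} We have \(S\cdot S=n\chi\) and \(K_{Z}\cdot S=-m\chi\). There is at most one irreducible compact complex curve in \(Z\), and any such curve is a smooth section of \(\pi\).
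\end{lemma}
\begin{proof} The vertical bundle \(\pi^{*}TM^{\otimes n}\) is a complex subbundle of \(TZ\). The quotient is \(\pi^{*}TM\), with the complex structure for which \(\partial_{\bar z}+\mu^{2}\partial_{z}\) has type \((0,1)\). As \(|\mu|<1\), this structure induces the given orientation of \(M\). Hence \(S\cdot S=n\chi\) and \(c_{1}(Z)\cdot S=(n+1)\chi\).

An irreducible compact curve \(D\) is homologous to \(\ell S\), where \(\ell\) is its intersection number with a fibre. Since \(D\) meets some fibre and is contained in none, positivity of intersections gives \(\ell\geq1\). Two distinct curves would have intersection number \(\ell\ell'n\chi<0\), which is impossible.

The normalization \(\tilde D\) maps to \(M\) with non-zero degree, so its genus is at least that of \(M\). The adjunction formula \cite[II.11]{BHPV} gives
\[-\chi\leq2\operatorname{genus}(\tilde D)-2\leq D\cdot D+K_{Z}\cdot D=-\chi\,\ell(m-n\ell),\]
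and the second inequality is strict if \(D\) is singular. For \(\ell\geq2\) the right hand side is \(\leq0\). So \(\ell=1\) and equality holds throughout. Thus \(D\) is smooth and meets each fibre once, transversally.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}] We use the following form of the solution of the Levi problem \cite{Gr1,Gr2,Nar}. If a complex manifold has a smooth exhaustion function which is strictly plurisubharmonic outside a compact set, then it is holomorphically convex. Moreover it admits a proper holomorphic map onto a Stein space which contracts the compact connected analytic subsets of positive dimension to finitely many points and is biholomorphic elsewhere. Proposition~\ref{prop:levi} and Lemma~\ref{lem:curve} now give the theorem.
\end{proof}

From now on \(D\) denotes the compact curve in \(Z\), with \(D=\emptyset\) if there is none. Pulling back functions from the Stein space, we see that
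\begin{equation}\label{eq:coords}
\mbox{at each point of }Z\setminus D,\mbox{ global holomorphic functions give local coordinates.}
\end{equation}

\section{Surjectivity of the Adjoint and Solutions of Finite Degree}

Fix \(N>m\) and \(a\) as in Theorem~\ref{thm:surj}, and put \(p:=\frac{N}{m}V(\lambda)+a\). We first realize \(F+p\) as the \(\bar\partial\)-operator of a line bundle.

Let \(\mathcal{E}\) be the smooth complex line bundle \(\pi^{*}(T^{*}M)^{\otimes N}\). In the local frame \((e^{\sigma}dz)^{N}\) a section is a function \(w'(z,\zeta)\), and we identify it with
\[w:=\mu^{N}w'.\]
This function on \(SM\times(0,\infty)\) does not depend on the coordinate, since it is the value of the section on \((e^{-\tau}v)^{\otimes N}\). Over \(Z\setminus S\), define
\begin{equation}\label{eq:dbar}
\bar\partial w(\overline{U}):=\overline{U}w,\qquad \bar\partial w(\overline{W}):=(F[\tau]+p[\tau])w.
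\end{equation}
By \eqref{eq:local}, in the local frame this operator is \(w'\mapsto\bar\partial w'+w'\vartheta\), where
\[\vartheta(\partial_{\bar\zeta})=0,\qquad \vartheta(\Xi)=\mu\left(iN\Lambda+e^{\sigma}p[\tau]\right).\]
Since \(p_{-m}=-iN\lambda_{-m}\), the terms in \(\mu^{-m}\) inside the bracket cancel. This is the reason for the coefficient \(N/m\). The remaining exponents are \(\geq-1\) and \(\equiv1\pmod n\), so \(\vartheta(\Xi)\) is a polynomial in \(\zeta\). Hence \(\vartheta\) is smooth across \(S\) and \(\bar\partial\vartheta=0\). Thus \eqref{eq:dbar} makes \(\mathcal{E}\) a holomorphic line bundle on \(Z\).

Put \(\mathcal{L}:=\mathcal{E}\otimes K_{Z}^{-1}\). By Lemma~\ref{lem:curve},
\begin{equation}\label{eq:deg}
\mathcal{L}\cdot S=-(N-m)\chi>0.
\end{equation}
Give \(K_{Z}\) the metric induced by \(\omega_{0}\), and give \(\mathcal{E}\) a metric for which the norm of a section is \(|w|\) when \(\tau\leq\tau_{0}\). Let \(H_{0}\) be the induced metric on \(\mathcal{L}\). We denote by \(\Theta(H)\) the real curvature form of a metric \(H\), normalized by \(\Theta(e^{-\Phi}H)=\Theta(H)+i\partial\bar\partial\Phi\).

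\begin{proposition}\label{prop:positive} For every sufficiently large \(s\) there is a metric \(H\) on \(\mathcal{L}\) such that \(\Theta(H)\) is positive and uniformly comparable to \(\omega_{0}\) on \(Z\), and \(H\) is comparable to \(\tau^{s}H_{0}\) near \(\tau=0\).
\end{proposition}
\begin{proof} We first check that \(\Theta(H_{0})\) is bounded. If a unit frame \(\epsilon\) of a Hermitian holomorphic line bundle satisfies \(\bar\partial\epsilon=\beta\otimes\epsilon\), the curvature form is \(i\,d(\beta-\bar\beta)\). Near \(\tau=0\) we use, on the covering, the frame \(w=1\) of \(\mathcal{E}\) and the frame of \(K_{Z}\) dual to \(U\wedge W\). In the first case \(\beta\) is regular by \eqref{eq:dbar}. In the second it is regular because \(d\) preserves regular forms. So \(\Theta(H_{0})\) is regular, and hence bounded.

Suppose that \(D\neq\emptyset\). By \eqref{eq:deg}, \(\mathcal{L}\) has positive degree on the smooth curve \(D\). After changing \(H_{0}\) on a compact set we may therefore assume that its curvature is positive on \(TD\). Let \(\delta=\sum\kappa_{j}|\sigma_{j}|^{2}\), where the \(\sigma_{j}\) are local holomorphic defining functions of \(D\) and the \(\kappa_{j}\geq0\) are finitely many cutoff functions with sum \(1\) along \(D\). At points of \(D\) the form \(i\partial\bar\partial\delta\) is semi-positive with kernel \(TD\). Multiplying by \(e^{-C\delta}\) with \(C\) large, we obtain a metric \(H_{1}\) which equals \(H_{0}\) outside a compact set and has positive curvature on an open set \(\mathcal{O}\supset D\). If \(D=\emptyset\), take \(H_{1}=H_{0}\) and \(\mathcal{O}=\emptyset\).

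Choose \(t_{0}\) so that the bounds of Proposition~\ref{prop:levi} hold on \(\{\psi\geq t_{0}\}\), and let \(Z_{1}:=\{\psi\leq t_{0}+1\}\). By \eqref{eq:coords} there are finitely many holomorphic functions \(f_{j}\) on \(Z\) such that the plurisubharmonic function \(\sum|f_{j}|^{2}\) is strictly plurisubharmonic at each point of the compact set \(Z_{1}\setminus\mathcal{O}\). Let \(\kappa\) have compact support and equal \(1\) near \(Z_{1}\). For \(C'\) large, the metric
\[H_{2}:=\exp\left(-C'\kappa\sum|f_{j}|^{2}\right)H_{1}\]
has positive curvature on \(Z_{1}\) and bounded curvature on \(Z\).

Finally let \(\phi\) be a smooth convex function on \(\mathbb{R}\) which vanishes for \(t\leq t_{0}\) and has slope \(1\) for \(t\geq t_{0}+1\). Then \(\phi(\psi)\) is plurisubharmonic on \(Z\), and \(i\partial\bar\partial\phi(\psi)=i\partial\bar\partial\psi\) outside \(Z_{1}\). For large \(s\) the metric \(H:=e^{-s\phi(\psi)}H_{2}\) has the required properties.
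\end{proof}

We shall apply the \(L^{2}\) existence theorem of H\"ormander and Andreotti--Vesentini \cite{Hor,AV} in the following form; see \cite[Chapter VIII, \S\S4 and 6]{Dem}.

\begin{theorem}[\sc{\(L^{2}\) existence}]\label{thm:L2} Let \((\mathcal{L},H)\) be a Hermitian holomorphic line bundle on a complex surface \(Z\), and suppose that \(\omega:=\Theta(H)\) is a complete K\"ahler metric. If \(\alpha\) is a smooth \(\bar\partial\)-closed \((0,1)\)-form with values in \(K_{Z}\otimes\mathcal{L}\) which is square integrable for \(H\) and \(\omega\), then \(\alpha=\bar\partial w\) for a smooth, square integrable section \(w\) of \(K_{Z}\otimes\mathcal{L}\).
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:surj}] Define an \(\mathcal{E}\)-valued \((0,1)\)-form by
\[\alpha(\overline{U})=0,\qquad \alpha(\overline{W})=h[\tau]=e^{-k\tau}h.\]
In the local frame, \(\alpha(\partial_{\bar\zeta})=0\) and \(\alpha(\Xi)=e^{\sigma}\mu^{1-N}h[\tau]\). The latter is a smooth function of \(z\) times \(\mu^{k+1-N}\), which by the hypothesis on \(k\) is a non-negative integer power of \(\zeta\). So \(\alpha\) is smooth on \(Z\) and \(\bar\partial\)-closed.

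Take \(H\) from Proposition~\ref{prop:positive} with \(s>3\). Its curvature is a complete K\"ahler metric, being comparable to \(\omega_{0}\). Near \(\tau=0\), square integrability of an \(\mathcal{E}\)-valued form means square integrability of its components in the frame \(\overline{U},\overline{W}\) against \(\tau^{s-3}d\Sigma^{3}d\tau\). The components of \(\alpha\) are bounded, so Theorem~\ref{thm:L2} applies. It gives a smooth section \(w\) of \(\mathcal{E}\) with
\[\overline{U}w=0,\qquad (F[\tau]+p[\tau])w=h[\tau],\qquad \int_{0}^{\tau_{0}}\|w(\cdot,\tau)\|^{2}_{L^{2}(SM)}\,\tau^{s-3}d\tau<\infty.\]
The first equation says that \(w'\) is holomorphic in \(\zeta\). Its Taylor expansion gives
\[w(\cdot,\tau)=\sum_{j\geq N}e^{-j\tau}w_{j},\qquad w_{j}\in\Omega_{j}.\]
Since \(\|w(\cdot,\tau)\|\geq e^{-j\tau}\|w_{j}\|\), the integral bound yields \(\|w_{j}\|^{2}\leq Cj^{s-2}\). Therefore \(\sum_{j\geq N}w_{j}\) converges to a distribution on \(SM\). The \(l\)-th Fourier mode of the second equation involves finitely many \(w_{j}\), and it is \(e^{-l\tau}\) times the \(l\)-th mode of the equation \((F+p)\sum w_{j}=h\). So the latter holds.
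\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}] Let \(f:=Fu-\frac{d}{m}V(\lambda)u+au\) and \(N:=d+m\). Take \(k>d\) with \(k\equiv d\pmod n\). Then \(k\geq d+n=N-1\) and \(k\equiv N-1\pmod n\). Theorem~\ref{thm:surj}, with \(-a\) in place of \(a\), gives \(w=\sum_{j\geq N}w_{j}\) such that
\[Fw+\tfrac{N}{m}V(\lambda)w-aw=\overline{u_{-k}}.\]
As \(f\) has degree \(d+1<N\), the bilinear pairing of \(f\) with \(w\) is zero. Since \(F\) has divergence \(V(\lambda)\), integration by parts gives
\[0=\int_{SM}fw\,d\Sigma^{3}=-\int_{SM}u\left(Fw+\tfrac{N}{m}V(\lambda)w-aw\right)d\Sigma^{3}=-\|u_{-k}\|^{2}.\]
If \(n=2\), the modes with \(k\not\equiv d\) vanish by parity. Hence \(u_{-k}=0\) for all \(k>d\). The same argument applied to \(\bar u\) and \(\bar a\) gives \(u_{k}=0\) for \(k>d\).
\end{proof}

\section{Entropy Production of Quadratic Thermostats}

We need the smooth Liv\v{s}ic theorem \cite{LMM}: for a transitive Anosov flow, a smooth function whose integral over every closed orbit vanishes is the derivative along the flow of a smooth function. The following lemma is standard \cite{Rue,DP}.

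\begin{lemma}\label{lem:zero} An Anosov thermostat has \(e=0\) iff it preserves \(\rho\,d\Sigma^{3}\) for some smooth \(\rho>0\). If \(\lambda\) is odd, \(\rho\) may be taken even.
\end{lemma}
\begin{proof} Invariance of \(\rho\,d\Sigma^{3}\) is equivalent to \eqref{eq:coh}, which gives \(e=0\) on integration against \(\nu\).

Conversely, let \(j^{u}\) and \(j^{s}\) be the infinitesimal logarithmic Jacobians of the flow on \(E^{u}\) and \(E^{s}\). Their sum has the same integrals as \(V(\lambda)\) against invariant measures. The H\"older potentials \(-j^{u}\) and \(j^{s}\) both have zero pressure, and \(\nu\) is the equilibrium state of \(-j^{u}\) \cite{BR}. If \(e=0\), then \(\int j^{s}d\nu=-\int j^{u}d\nu\), so \(\nu\) is also the equilibrium state of \(j^{s}\). Two H\"older potentials with the same pressure and the same equilibrium state are cohomologous \cite{FH}. Hence \(V(\lambda)\) integrates to zero over every closed orbit, and the Liv\v{s}ic theorem solves \eqref{eq:coh}. If \(\lambda\) is odd, the even part of \(\log\rho\) is again a solution.
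\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quad}] Suppose (1) holds and let \(\rho\) be given by Lemma~\ref{lem:zero}. Then \(P:=\rho^{-1/2}\) satisfies
\begin{equation}\label{eq:P}
XP+\lambda VP-\tfrac12V(\lambda)P=0.
\end{equation}
Theorem~\ref{thm:degree}, with \(m=2\), \(d=1\) and \(a=0\), shows that \(P\) has degree \(1\). So (1) implies (2). The converse is contained in Lemma~\ref{lem:zero}.

A positive function of degree \(1\) has the form \(P=P_{0}+\langle b,v\rangle\) with \(P_{0}>|b|\). Setting \(e^{2f}:=P_{0}^{2}-|b|^{2}\) and \(J:=-e^{-3f}b\), we see that these functions are exactly those in \eqref{eq:class}, with \(f\) and \(J\) arbitrary. The mean of \(P^{-1}\) over a fibre is \((P_{0}^{2}-|b|^{2})^{-1/2}\). Differentiating this identity in \(b\) gives
\[\frac{1}{2\pi}\int_{S_{x}M}P^{-2}v\,d\theta=J(x),\qquad\mbox{and hence}\qquad \frac{1}{2\pi}\int_{S_{x}M}X(P^{-2})\,d\theta=\operatorname{div}J(x).\]
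The flow preserves \(P^{-2}d\Sigma^{3}\) iff
\[V(\lambda P^{-2})=-X(P^{-2}).\]
This holds iff \(\operatorname{div}J=0\) and \(\lambda P^{-2}=B-V^{-1}X(P^{-2})\) for some \(B\in C^{\infty}(M)\). So (2) and (3) are equivalent.

It remains to see that \eqref{eq:class} always defines a function of degree \(2\). Fix \(x\in M\), and let \(\mathcal{T}\) be the five dimensional space of real trigonometric polynomials of degree \(2\) on \(S_{x}M\). The linear map
\[\ell\mapsto\tfrac12PV\ell-\ell VP=\tfrac12P^{3}V(\ell P^{-2})\]
sends \(\mathcal{T}\) to itself, because the modes \(\pm3\) cancel. Its kernel is \(\mathbb{R}P^{2}\), the line spanned by the square of \(P\). Its image is therefore the hyperplane \(\{t\in\mathcal{T}:\int tP^{-3}d\theta=0\}\). When \(\operatorname{div}J=0\), this hyperplane contains \(XP\). So some \(\ell\in\mathcal{T}\) solves \(V(\ell P^{-2})=-X(P^{-2})\), and on \(S_{x}M\) the function \(\lambda\) differs from \(\ell\) by a multiple of \(P^{2}\).
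\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pencil}] We have \(q=q_{-2}+q_{2}\). Whenever \(e(s)=0\), Theorem~\ref{thm:quad} provides a positive solution \(P=P_{-1}+P_{0}+P_{1}\) of \eqref{eq:P}, with \(\lambda=\lambda_{0}+sq\).

(1) The second Fourier mode of \eqref{eq:P} is \(\eta_{+}P_{1}=isP_{0}q_{2}\). That \(q\) is divergence free means \(\eta_{-}q_{2}=0\), and the adjoint of \(\eta_{+}\) is \(-\eta_{-}\). Taking the inner product with \(q_{2}\) gives \(s\int P_{0}|q_{2}|^{2}d\Sigma^{3}=0\). As \(P_{0}>0\), this is impossible for \(s\neq0\) and \(q\neq0\).

(2) Put \(\beta:=P_{-1}+P_{1}\) and normalize \(P_{0}\) to have mean \(1\). The even and odd parts of \eqref{eq:P} are
\begin{equation}\label{eq:split}
X\beta=\tfrac{s}{2}P_{0}V(q),\qquad XP_{0}=s\left(\tfrac12\beta V(q)-qV\beta\right).
\end{equation}
The operator \(\eta_{+}\) is elliptic on \(\Omega_{1}\), and it is injective there because \(M\) has no conformal vector fields. Hence \(\|\beta\|_{H^{1}}\leq C\|X\beta\|_{L^{2}}\) for every real \(1\)-form \(\beta\). By \eqref{eq:split} and the Poincar\'e inequality,
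\[\|P_{0}-1\|_{L^{2}}\leq C|s|\,\|\beta\|_{L^{2}}\leq C's^{2}\|P_{0}\|_{L^{2}}.\]
So \(P_{0}\to1\) in \(L^{2}\) along our sequence. It follows that \(2\beta/s\) converges in \(H^{1}\) to a \(1\)-form \(\beta'=\langle b,v\rangle\) with \(X\beta'=V(q)\), and \(b\) is smooth by ellipticity.

Let \(T\) be the symmetrized covariant derivative of \(b\). Then \(V(q)=T(v,v)\), so \(\operatorname{div}b=\operatorname{tr}T=0\), and \(q=-\frac14V^{2}q=-\frac12T(v,v^{\perp})\). By \eqref{eq:split}, the exact \(1\)-forms \(4s^{-2}XP_{0}\) converge in \(L^{2}\) to
\[\langle b,v\rangle T(v,v)+\langle b,v^{\perp}\rangle T(v,v^{\perp})=T(v,b)=\tfrac14d|b|^{2}(v)+\tfrac12\langle\nabla^{g}_{b}b,v\rangle.\]
An \(L^{2}\) limit of exact forms is exact, so \(\nabla^{g}_{b}b\) is a gradient.
\end{proof}

\section{Entropy Production and Completeness of Affine Connections}

The geodesics of a connection do not depend on its torsion, so we take \(\nabla=\nabla^{g}+\Gamma\) with \(\Gamma\) symmetric. On \(SM\) define
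\[\lambda:=-\langle\Gamma(v,v),v^{\perp}\rangle,\qquad \varsigma:=\langle\Gamma(v,v),v\rangle,\qquad \operatorname{tr}\Gamma(v):=\operatorname{tr}\big(\Gamma(v,\cdot)\big).\]
Then \(\lambda\) is projective, and it defines the thermostat of \(\nabla\). Applying \(V\) to \(\lambda\) gives
\begin{equation}\label{eq:trace}
V(\lambda)=3\varsigma-2\operatorname{tr}\Gamma.
\end{equation}
Along a geodesic \(\gamma\) of \(\nabla\), the derivative of \(\log|\dot\gamma|_{g}\) with respect to \(g\)-arc length is \(-\varsigma\).

\begin{lemma}\label{lem:killing} Suppose that \(\nabla\) is Anosov and that \(FP=2\varsigma P\) for a smooth, positive, even function \(P\). Then there is a Riemannian metric \(\hat g\) for which all geodesics of \(\nabla\) have constant speed. If \(\nabla=\nabla^{\hat g}+\hat\Gamma\), the thermostat of \(\nabla\) with respect to \(\hat g\) is the Gaussian thermostat
\[\hat\lambda=2\operatorname{tr}\hat\Gamma(v^{\perp}),\]
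where the rotation is that of \(\hat g\).
\end{lemma}
\begin{proof} By \eqref{eq:trace}, the equation for \(P\) reads
\[FP-\tfrac23V(\lambda)P-\tfrac43(\operatorname{tr}\Gamma)P=0.\]
Theorem~\ref{thm:degree}, with \(m=3\) and \(d=2\), shows that \(P\) has degree \(2\). Being even and positive, it equals \(\hat g(v,v)\) for a Riemannian metric \(\hat g\). The equation \(FP=2\varsigma P\) says that \(\hat g(\dot\gamma,\dot\gamma)=|\dot\gamma|_{g}^{2}P\) is constant along geodesics.

Now use \(\hat g\) as the background metric. Then \(\hat\varsigma=0\), and \eqref{eq:trace} becomes \(V(\hat\lambda)=-2\operatorname{tr}\hat\Gamma\). Since \(\hat\lambda\) is odd, this determines it as stated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aff}] (1) A time change of a Riemannian geodesic flow preserves a smooth volume, and so has \(e=0\).

Conversely, suppose that \(e=0\). Adding \(\upsilon\otimes\mathrm{Id}+\mathrm{Id}\otimes\upsilon\) to \(\Gamma\), for a \(1\)-form \(\upsilon\), does not change \(\lambda\) and adds \(3\upsilon\) to \(\operatorname{tr}\Gamma\). So we may assume that \(\operatorname{tr}\Gamma=0\), which means that the area form \(dA_{g}\) is parallel for \(\nabla\). Let \(\rho\) be the even density of Lemma~\ref{lem:zero}. By \eqref{eq:coh} and \eqref{eq:trace}, \(P:=\rho^{-2/3}\) satisfies \(FP=2\varsigma P\), and Lemma~\ref{lem:killing} applies.

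The remaining step is the classical passage from a Killing tensor to a metric (cf.~\cite{BDE}). Write \(dA_{g}=e^{f}dA_{\hat g}\). As this form is parallel, \(\operatorname{tr}\hat\Gamma=df\), and so \(\hat\lambda=2\,df(v^{\perp})\). The geodesics of \(e^{2\phi}\hat g\) are exactly the curves whose geodesic curvature for \(\hat g\) is \(d\phi(v^{\perp})\). Thus \(\nabla\) has the same unparametrized geodesics as \(e^{4f}\hat g\).

(2) The geodesics of a metric connection have constant speed, so on a closed surface they are complete.

Conversely, suppose that \(\nabla\) is complete. On each circuit of a closed orbit of \(F\), the speed of the corresponding geodesic is multiplied by \(\exp(-\oint\varsigma)\). If \(\oint\varsigma\neq0\), the geodesic would make infinitely many circuits in finite forward or backward time, and could not be extended. Hence \(\varsigma\) integrates to zero over every closed orbit. The Liv\v{s}ic theorem gives a smooth \(u\) with \(Fu=2\varsigma\). Since \(\varsigma\) and \(\lambda\) are odd, we may take \(u\) even. Apply Lemma~\ref{lem:killing} to \(P=e^{u}\), and let \(E\) be the vector field with \(\hat g(E,\cdot)=2\operatorname{tr}\hat\Gamma\). The geodesics of \(\nabla\) have constant speed and solve
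\[\nabla^{\hat g}_{\dot\gamma}\dot\gamma=\hat g(\dot\gamma,\dot\gamma)E-\hat g(E,\dot\gamma)\dot\gamma.\]
This is the equation of the Gaussian thermostat with field \(E\). It is also the geodesic equation of the connection
\[\tilde\nabla_{A}A':=\nabla^{\hat g}_{A}A'-\hat g(A,A')E+\hat g(E,A')A,\]
which preserves \(\hat g\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:douglas}] A Finsler geodesic flow preserves its Liouville volume. By Lemma~\ref{lem:zero} and Theorem~\ref{thm:aff}, the geodesics of our Douglas metric are therefore those of a Riemannian metric \(g\), whose geodesic flow is Anosov and so transitive. The rest is a standard argument.

Let \(\phi\) be the restriction of the Finsler norm to the unit tangent bundle of \(g\), and let \(\omega^{1},\omega^{2},\omega^{3}\) be the coframe dual to \(X,-X_{\bot},V\). Then \(d\omega^{1}=\omega^{3}\wedge\omega^{2}\) and \(d\omega^{2}=-\omega^{3}\wedge\omega^{1}\). The Hilbert form is \(\Upsilon=\phi\,\omega^{1}+V(\phi)\,\omega^{2}\), and
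\[d\Upsilon=(V^{2}\phi+\phi)\,d\omega^{1}+R\,\omega^{1}\wedge\omega^{2}\]
for some function \(R\). The Finsler geodesics are the characteristics of \(d\Upsilon\), so \(i_{X}d\Upsilon=0\), which forces \(R=0\). Applying \(d\) gives \(X(V^{2}\phi+\phi)=0\), and by transitivity \(V^{2}\phi+\phi\) is a constant \(c\). Hence \(\phi=c+\beta(v)\) for a \(1\)-form \(\beta\) on \(M\), and \(c>0\) because it is the fibre average of \(\phi\). Now \(\Upsilon-c\,\omega^{1}\) is the pullback of \(\beta\) and is closed, so \(d\beta=0\).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ain} G. Ainsworth, \emph{The magnetic ray transform on Anosov surfaces}, Discrete Contin. Dyn. Syst. \textbf{35} (2015), 1801--1816.

\bibitem{AV} A. Andreotti, E. Vesentini, \emph{Carleman estimates for the Laplace--Beltrami equation on complex manifolds}, Publ. Math. IH\'ES \textbf{25} (1965), 81--130.

\bibitem{BHPV} W. Barth, K. Hulek, C. Peters, A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

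\bibitem{Ben} Y. Benoist, \emph{Convexes divisibles I}, in: Algebraic groups and arithmetic, Tata Inst. Fund. Res., 2004, 339--374.

\bibitem{BLP} J. Bohr, T. Lefeuvre, G.P. Paternain, \emph{Invariant distributions and the transport twistor space of closed surfaces}, J. Lond. Math. Soc. (2) \textbf{109} (2024), e12894.

\bibitem{BP1} J. Bohr, G.P. Paternain, \emph{The transport Oka--Grauert principle for simple surfaces}, J. \'Ec. polytech. Math. \textbf{10} (2023), 727--769.

\bibitem{BP2} J. Bohr, G.P. Paternain, \emph{Zoll magnetic structures and ruled surfaces}, arXiv:2606.25173.

\bibitem{BR} R. Bowen, D. Ruelle, \emph{The ergodic theory of Axiom A flows}, Invent. Math. \textbf{29} (1975), 181--202.

\bibitem{BDE} R. Bryant, M. Dunajski, M. Eastwood, \emph{Metrisability of two-dimensional projective structures}, J. Differential Geom. \textbf{83} (2009), 465--499.

\bibitem{DP} N.S. Dairbekov, G.P. Paternain, \emph{Entropy production in Gaussian thermostats}, Comm. Math. Phys. \textbf{269} (2007), 533--543.

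\bibitem{Dem} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem{FH} T. Fisher, B. Hasselblatt, \emph{Hyperbolic flows}, European Mathematical Society, 2019.

\bibitem{Ghys} E. Ghys, \emph{Flots d'Anosov sur les 3-vari\'et\'es fibr\'ees en cercles}, Ergodic Theory Dynam. Systems \textbf{4} (1984), 67--80.

\bibitem{Gr1} H. Grauert, \emph{On Levi's problem and the imbedding of real-analytic manifolds}, Ann. of Math. \textbf{68} (1958), 460--472.

\bibitem{Gr2} H. Grauert, \emph{\"Uber Modifikationen und exzeptionelle analytische Mengen}, Math. Ann. \textbf{146} (1962), 331--368.

\bibitem{Gui} C. Guillarmou, \emph{Invariant distributions and X-ray transform for Anosov flows}, J. Differential Geom. \textbf{105} (2017), 177--208.

\bibitem{GK} V. Guillemin, D. Kazhdan, \emph{Some inverse spectral results for negatively curved 2-manifolds}, Topology \textbf{19} (1980), 301--312.

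\bibitem{Hor} L. H\"ormander, \emph{\(L^{2}\) estimates and existence theorems for the \(\bar\partial\) operator}, Acta Math. \textbf{113} (1965), 89--152.

\bibitem{LM} C. LeBrun, L.J. Mason, \emph{Zoll manifolds and complex surfaces}, J. Differential Geom. \textbf{61} (2002), 453--535.

\bibitem{LMM} R. de la Llave, J.M. Marco, R. Moriy\'on, \emph{Canonical perturbation theory of Anosov systems and regularity results for the Livsic cohomology equation}, Ann. of Math. \textbf{123} (1986), 537--611.

\bibitem{Maz} R. Mazzeo, \emph{Elliptic theory of differential edge operators I}, Comm. Partial Differential Equations \textbf{16} (1991), 1615--1664.

\bibitem{Met1} T. Mettler, \emph{Weyl metrisability of two-dimensional projective structures}, Math. Proc. Cambridge Philos. Soc. \textbf{156} (2014), 99--113.

\bibitem{Met2} T. Mettler, \emph{Geodesic rigidity of conformal connections on surfaces}, Math. Z. \textbf{281} (2015), 379--393.

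\bibitem{MP} T. Mettler, G.P. Paternain, \emph{Holomorphic differentials, thermostats and Anosov flows}, Math. Ann. \textbf{373} (2019), 553--580.

\bibitem{Nar} R. Narasimhan, \emph{The Levi problem for complex spaces II}, Math. Ann. \textbf{146} (1962), 195--216.

\bibitem{OR} N.R. O'Brian, J.H. Rawnsley, \emph{Twistor spaces}, Ann. Global Anal. Geom. \textbf{3} (1985), 29--58.

\bibitem{Pat} G.P. Paternain, \emph{Regularity of weak foliations for thermostats}, Nonlinearity \textbf{20} (2007), 87--104.

\bibitem{PSU} G.P. Paternain, M. Salo, G. Uhlmann, \emph{Spectral rigidity and invariant distributions on Anosov surfaces}, J. Differential Geom. \textbf{98} (2014), 147--181.

\bibitem{Rue} D. Ruelle, \emph{Positivity of entropy production in nonequilibrium statistical mechanics}, J. Statist. Phys. \textbf{85} (1996), 1--23.

\bibitem{Woj} M.P. Wojtkowski, \emph{W-flows on Weyl manifolds and Gaussian thermostats}, J. Math. Pures Appl. \textbf{79} (2000), 953--974.

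\end{thebibliography}

\end{document}
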